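# Group cohomology completely classifies two-dimensional symmetry-protected phases

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that short-range entangled states of two-dimensional quantum spin systems with an on-site symmetry $G$ are classified by the Borel cohomology group $H^3(G,U(1))$, up to symmetric quasi-local evolution and addition of product states. Here $G$ is any compact Lie group, finite or not, and it may contain antiunitary elements. This proves the two-dimensional case of the conjecture of Chen, Gu, Liu and Wen. Every class is realized by a finite-range gapped Hamiltonian with finite-dimensional spins. For finite $G$, the classification also holds for finite-depth circuits.

## 1. Introduction

Bachmann and Nachtergaele [1] studied how a compact symmetry group refines the classification of gapped phases, and constructed invariants. The goal of this program is a *complete* invariant. For states that become trivial when the symmetry is ignored, Chen, Gu, Liu and Wen [2] proposed $H^{d+1}(G,U(1))$ in dimension $d$. The best previous results are as follows.

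- **One dimension.** Completeness was proved for finite groups by Ogata [3] and Kapustin–Sopenko–Yang [4], and for compact groups by Carvalho–De Roeck–Jappens [5]. De Roeck–Fraas–Carvalho [6] showed that unique gapped ground states of finite-range chains are short-range entangled.
- **Invariants in two dimensions.** Ogata [7] and Sopenko [8] constructed $H^3$-valued indices for finite unitary groups. Invariants for Lie groups were given by Kapustin–Sopenko [9] and Kubota [10]. Czajka–Geiko–Thorngren [11] developed a homotopical classification up to blend equivalence.
- **Completeness in two dimensions.** Bols, De Roeck, De Wilde and Carvalho [12] proved it for finite unitary groups and states prepared by a finite-depth circuit *that commutes with the symmetry*. They state the general case as an open problem.

We prove completeness in two dimensions without these restrictions.

### 1.1 Definitions

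Fix a compact Lie group $G$ and a continuous homomorphism $s:G\to\{\pm1\}$. The sites are the points of $(\mathbb Z+\frac12)^2$, with the sup distance and balls $B_r(x)$. A region of the plane is identified with the sites in it.

A *system* has at each site a separable Hilbert space $\mathcal H_x$ with a strongly continuous representation of $G$. An element $g$ acts unitarily if $s(g)=1$ and antiunitarily otherwise. It is a *spin system* if these representations are finite-dimensional and fall into finitely many isomorphism types.

Write $\mathcal A_X=B(\mathcal H_X)$ for finite $X$, and take norm closures for infinite $X$. Let $\beta_g$ be the induced action on observables. All states are locally normal, and product states are pure unless a partition is specified. A state $\psi$ is *invariant* if $\psi(\beta_gA)=\psi(A)$ for all $g$ and all self-adjoint $A$.

A *decay function* is a positive nonincreasing function that decays faster than every power. An observable is *$b$-localized at $x$* if it equals $\sum_{r\ge0}A_r$ with $A_r\in\mathcal A_{B_r(x)}$ and $\|A_r\|\le b(r)$. An *interaction with bound $b$* is a family $F_x=\sum_rF_{x,r}$ of such sums, with self-adjoint terms and $b$ a decay function.

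An *evolution with bound $b$* is the automorphism generated in unit time by a piecewise continuous path of such interactions. It is *symmetric* if every $iF_{x,r}(t)$ is invariant. Gapped paths of Hamiltonians produce evolutions of this kind [13].

An *SPT state* is an invariant state $\omega\circ\alpha$, where $\omega$ is a product state and $\alpha$ is an arbitrary evolution. We write $\psi_1\sim\psi_2$ if
$$\psi_2\otimes\pi_2=(\psi_1\otimes\pi_1)\circ\sigma$$
for a symmetric evolution $\sigma$ and invariant product states $\pi_i$ on spin systems. The two algebras are identified sitewise, compatibly with $\beta$.

A state $\varphi$ is a *gapped ground state* of an interaction $H=\sum h_x$ if, for some $\gamma>0$ and all local $A$,
$$\varphi(A^*[H,A])\ge\gamma\big(\varphi(A^*A)-|\varphi(A)|^2\big).\tag{1}$$

Let $\mathbb T=\mathbb R/2\pi\mathbb Z$. The group acts on functions $G^n\to\mathbb T$ by
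$$(h\theta)(g_1,\dots,g_n)=s(h)\,\theta(h^{-1}g_1,\dots,h^{-1}g_n).$$
An $n$-cochain is an everywhere defined invariant Borel function on $G^{n+1}$. The alternating coboundary defines the groups $H^n(G,\mathbb T)$.

For $n\ge1$ it is known that $H^n(G,\mathbb T)\cong H^{n+1}(BG;\mathbb Z_s)$, with coefficients twisted by $s$ [14]. In particular $H^2(G,\mathbb T)$ is finite. For unitary $U(1)$, $SU(2)$ and $SO(3)$, the group $H^3(G,\mathbb T)$ is $\mathbb Z$.

### 1.2 Results

**Theorem 1.** *There is a map $\kappa$ from SPT states on two-dimensional spin systems to $H^3(G,\mathbb T)$ such that:*

*(a) $\kappa(\psi\otimes\psi')=\kappa(\psi)+\kappa(\psi')$.*

*(b) $\psi\sim\psi'$ if and only if $\kappa(\psi)=\kappa(\psi')$.*

*(c) Every class is attained by a gapped ground state of a translation-invariant, finite-range, $G$-invariant interaction on a spin system.*

The main new assertion is the "if" in (b). It is new already for $G=\mathbb Z_2$.

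**Theorem 2.** *For finite $G$, the classification by $H^3(G,\mathbb T)$ remains true when evolutions are replaced by finite-depth circuits, and symmetric evolutions by finite-depth circuits with invariant gates.*

This solves the problem left open in [12]. It also shows that, after adding ancillas, every such state is prepared by a circuit commuting with the symmetry.

**Corollary 3.**

1. *Suppose two invariant interactions have gapped ground states that are SPT states of equal index. After adding ancillas, the interactions and ground states are joined by an invariant path with a uniform gap in the sense of (1).*
2. *For finite unitary $G$, Sopenko's index is complete on SPT states.*
3. *Let $s\equiv1$. Call $\psi$ invertible if some $\psi\otimes\psi'$ is an evolved product state, ignoring symmetry. Invariant invertible states modulo $\sim$ form the group $\mathrm{Inv}\times H^3(G,\mathbb T)$, where $\mathrm{Inv}$ is the corresponding group without symmetry.*

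As in [4, 5, 8, 12], and unlike [1], the classification allows ancillas. The paths in Corollary 3 are quasi-local and need not be translation invariant.

### 1.3 Method

Tile the plane with large bricks and attach a label $g_f\in G$ to each brick $f$. Disentangle its interior with the $g_f$-rotated copy of a non-symmetric disentangler. This leaves one-dimensional states on the edges, and removing those leaves states at the vertices. All of them can be removed equivariantly in the labels.

Now make the labels quantum. The controlled gates become symmetric, and the only entanglement left is a local phase in the wave function of the labels. Its triple difference at a vertex is the 3-cocycle. Quasi-local tails make this construction approximate, so we finish with a stability theorem that removes the error exactly.

The cell-by-cell picture comes from Kitaev's proposal (see [10]) and from decorated domain walls [15]. Group-valued ancillas serve as reference frames in [16] and are used to disentangle symmetries in [17]. Our edge cut uses the split property, as in [3, 4]. The gap estimate adapts [18].

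## 2. Preliminaries

The proof passes through general systems. Write $\approx$ for the version of $\sim$ that allows infinite-dimensional ancillas, and $\mathbf 1$ for the class of invariant product states. The symbol $b'$ denotes a decay function depending only on $b$, and may change from line to line.

The *truncation* $\alpha_X$ of an evolution keeps only the terms with $B_r(x)\subset X$. We generate products and inverses by concatenating and reversing paths, so these operations commute with truncation. The evolution $\alpha^g=\beta_g\alpha\beta_g^{-1}$ has the same bound as $\alpha$.

We use two standard consequences of Lieb–Robinson bounds [19, 9]. Their constants do not depend on the dimensions of the sites.

**(LR1)** Let $\alpha,\alpha'$ have bound $b$, with generators that differ only in terms whose balls meet $Z$. For finite or infinite $X$ and $A\in\mathcal A_X$,
$$\|\alpha(A)-\alpha'(A)\|\le\|A\|\sum_{x\in X}b'(\operatorname{dist}(x,Z)).$$

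**(LR2)** Let $\tau_u$ be the dynamics of an interaction with bound $b$, and let $w$ be a fixed bounded, rapidly decaying function. If $A$ is $b$-localized at $x$, then $\int w(u)\tau_u(A)\,du$ is $b'$-localized at $x$.

To obtain (LR2) at distance $r$, discard the times $|u|>r^{1/4}$ and the terms of radius greater than $r^{1/2}$, and use the finite-range bound.

Say that $\alpha$ has *spread $b$* if, for $A\in\mathcal A_{B_r(x)}$ and $k\ge1$, both $\alpha^{\pm1}(A)$ lie within $(2r+1)^2b(k)\|A\|$ of $\mathcal A_{B_{r+k}(x)}$. Such an $\alpha$ preserves localization uniformly. By (LR1), an evolution with bound $b$ has spread $b'$. This remains true, *uniformly in $L$*, after grouping $L\times L$ blocks into single sites, because $\sup_LL^2b'(kL)$ decays rapidly in $k$.

**Invariant gates.** A bounded-range, finite-depth circuit with invariant gates becomes a symmetric evolution after adding a spare qubit at each site. On this qubit $G$ acts trivially or by complex conjugation, according to $s$. Indeed, let $V$ be an invariant gate, $R$ its spectral projection at $-1$, and $Y$ its principal logarithm on the complement. Then
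$$V\otimes1=\exp\left(Y\otimes1+\pi R\otimes\begin{pmatrix}0&-1\\1&0\end{pmatrix}\right),$$
and the exponent is invariant and skew-adjoint.

**The reference state.** In $\psi=\omega\circ\alpha$ we always take $\omega$ invariant. For spin systems this loses nothing. Add the ancilla $\mathbb C\oplus\overline{\mathcal H_x}$ in the state $1\in\mathbb C$. Each site then contains an invariant unit vector depending only on its type, and we absorb an on-site rotation into $\alpha$. It follows that $\psi=\omega\circ\alpha^g$ for every $g$.

Let $\Omega_x$ be the vectors of $\omega$ and $\Omega$ its GNS vector. Let $P_X$ project onto $\bigotimes_{x\in X}\Omega_x$, and put $n_x=1-P_{\{x\}}$. Let $E_X$ be the positive map onto $\mathcal A_X$ that evaluates $\omega$ outside $X$.

## 3. Almost product states are trivial

In this section $o(1)$ tends to zero with $\varepsilon$, at a rate depending only on $b$.

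**Lemma 3.1.** *Let $A$ be self-adjoint and $b$-localized at $x$.*

*(a) If $\|A\Omega\|\le\varepsilon$, there is a self-adjoint $b'$-localized $v$ with $v\Omega=A\Omega$ and $\|v\|=o(1)$.*

*(b) If $A\Omega=0$, then $A\le\sum_yb'(|x-y|)n_y$.*

*(c) If $A\Omega=0$ and $A\ge-\varepsilon$, then $A\ge-\sum_yk(x-y)n_y$. Here $k\ge0$ depends only on $b$ and $\varepsilon$, and $\sum k=o(1)$.*

*Proof.* Put $A_r=(E_{B_r(x)}-E_{B_{r-1}(x)})A$, omitting the second term for $r=0$. Then $\|A_r\|\le b'(r)$. Since $E_X(A)\Omega=P_{X^c}A\Omega$, also $\|A_r\Omega\|\le\|A\Omega\|$.

For (a), write $P_r=P_{B_r(x)}$ and set $v=\sum_r(A_rP_r+P_rA_r-P_rA_rP_r)$. The $r$-th term has norm at most $3\min(\varepsilon,b'(r))$.

If $A\Omega=0$, then $A_rP_r=0$, and so
$$\pm A_r\le b'(r)(1-P_r)\le b'(r)\sum_{y\in B_r(x)}n_y.$$
This gives (b). For (c), use this bound for $r>R$, together with $E_{B_R(x)}A\ge-\varepsilon(1-P_R)$. Then $\sum k\le\varepsilon(2R+1)^2+\sum_{r>R}(2r+1)^2b'(r)$. Let $R\to\infty$ slowly. ∎

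Let $\varphi=\omega\circ\alpha$, where $\alpha$ is an evolution with spread $b$. Its *parent interaction* is $p_x=\alpha^{-1}(n_x)$. Call an interaction $h$ with bound $b$ *$(b,\varepsilon)$-adapted* to $\varphi$ if, for all $x$,
$$h_x\ge0,\qquad\varphi(h_x)\le\varepsilon,\qquad p_x\le\varepsilon+\sum_yb(|x-y|)h_y .$$
These conditions are convex in $h$.

**Proposition 3.2.** *For every $b$ there is $\varepsilon>0$ with the following property. Let $h(t)$ be a piecewise linear path of $(b,\varepsilon)$-adapted interactions, with dynamics $\tau^t$, such that $\varphi(h_x(0))=0$ for all $x$. Then $\varphi\circ\sigma_t$ is a gapped ground state of $h(t)$, where $\sigma_t$ is generated by*
$$K_x(t)=\int W(u)\,\tau^t_u(\dot h_x(t))\,du\tag{2}$$
*for a real, odd, rapidly decaying function $W$.*

*Proof.* We use the spectral flow [13]. For a differentiable path of bounded Hamiltonians with a simple lowest eigenvalue and gap at least $\gamma$, the generator $\int W(u)\tau_u(\dot H)\,du$ transports the ground state. The function $W$ depends only on $\gamma$.

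Both (1) and (2) are covariant under $\alpha$. After enlarging $b$, we may therefore assume $\varphi=\omega$ and $p_x=n_x$.

*Step 1: an unperturbed gap.* Fix $t$. Since $\|h_x\Omega\|^2\le\|h_x\|\varepsilon$, Lemma 3.1(a) gives $h_x=h^0_x+v_x$ with $h^0_x\Omega=0$ and $\|v_x\|=o(1)$. For a finite square $X$ put
$$H^0=\sum_xE_Xh_x^0,\qquad V=\sum_xE_X(v_x-\omega(v_x)),\qquad N=\sum_{x\in X}n_x .$$
The first two sums run over all sites and converge in norm.

The operator $\sum_yb(|x-y|)h^0_y-n_x$ is uniformly localized, annihilates $\Omega$, and is at least $-o(1)$. Apply Lemma 3.1(c), then $E_X$, and sum over $x$. For small $\varepsilon$ this gives
$$H^0\ge4\gamma N,\qquad\gamma^{-1}=8\sum_{y\in\mathbb Z^2}b(|y|).$$

*Step 2: the gap survives.* Suppose $H^\lambda=H^0+\lambda V$ has a simple lowest eigenvalue and gap at least $\gamma$ for all $\lambda\le\lambda_*\le1$. Let $S_\lambda$ be its spectral flow. Put $\mathcal F_\lambda(A)=\int w(u)e^{iuH^\lambda}Ae^{-iuH^\lambda}du$, where $w$ is a real Schwartz function with $\int w=1$ and Fourier support in $(-\gamma,\gamma)$.

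Write $H^\lambda_x$ for the terms of $H^\lambda$, and set
$$Z_x=S_\lambda^*\mathcal F_\lambda(H_x^\lambda)S_\lambda-\mathcal F_0(H^0_x).$$
Then $\sum_xZ_x=S_\lambda^*H^\lambda S_\lambda-H^0$. By the choice of $w$, each $Z_x$ has $\Omega$ as an eigenvector.

By (LR1) and (LR2), the $Z_x$ are uniformly localized. They have norm $o(1)$ by Duhamel's formula, because $V$ and the generator of $S_\lambda$ have uniformly localized terms of norm $o(1)$. Lemma 3.1(c), applied to $Z_x-\omega(Z_x)$, now gives
$$S_\lambda^*H^\lambda S_\lambda-\inf\operatorname{spec}H^\lambda\ge H^0-o(1)N\ge3\gamma N .$$
So the gap is in fact at least $3\gamma$. By continuity in $\lambda$, this holds up to $\lambda=1$.

*Step 3: infinite volume.* We have shown that $\sum_xE_X(h_x(t)-\omega(h_x(t)))$ has a unique ground state and gap at least $3\gamma$, for all $t$ and $X$. At $t=0$ the ground state is $\Omega$. Transport it by the spectral flow in $t$. As $X$ grows, the terms of the generator converge to (2) and remain uniformly localized. Hence the ground states converge to $\omega\circ\sigma_t$, and (1) passes to the limit. ∎

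If the $h_x(t)$ are invariant, then $\beta_g\tau_u^t=\tau^t_{s(g)u}\beta_g$. Since $W$ is odd, $iK_x$ is invariant, and we may average its decomposition over $G$. Thus $\sigma_t$ is symmetric.

**Lemma 3.3.** *Let $\varphi=\omega\circ\alpha$ and $\varphi'=\omega\circ\alpha'$ have spread $b$ and parent interactions $p,p'$. If $\varphi(p'_x)\le\varepsilon$ for all $x$, then $p'$ is $(b',o(1))$-adapted to $\varphi$. The only gapped ground state of $p'$ is $\varphi'$.*

*Proof.* Conjugate so that $\alpha'$ is the identity and $p'_x=n_x$. On a finite set $X$, the states $\varphi$ and $\omega$ differ by at most $2\sqrt{|X|\varepsilon}$. Since $\varphi(p_x)=0$ and $p_x$ is localized, $\|p_x\Omega\|^2=\omega(p_x)=o(1)$. Parts (a) and (b) of Lemma 3.1 give $p_x\le o(1)+\sum_yb'(|x-y|)n_y$.

For uniqueness, insert $A=|\Omega_x\rangle\langle\xi|$ with $\xi\perp\Omega_x$ in (1). This forces $|\xi\rangle\langle\xi|$ to have expectation zero. ∎

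**Corollary 3.4.** *For every $b$ there is $\varepsilon>0$ such that the following holds. Let $\varphi=\omega\circ\alpha$, where $\varphi$ and $\omega$ are invariant and $\alpha$ has spread $b$. If $\varphi(n_x)\le\varepsilon$ for all $x$, then a symmetric evolution takes $\varphi$ exactly to $\omega$.*

*Proof.* The interaction $\beta_g(p)$ is the parent of $\varphi=\omega\circ\alpha^g$. By Lemma 3.3 it is adapted to $\varphi$, and so is $n$. Apply Proposition 3.2 to the segment from the Haar average $\int\beta_g(p)\,dg$ to $n$. ∎

## 4. Invariant phase functions

Let $\ell\ge2$ be an integer and $L=100\ell$. Tile the plane by the translates of $[0,2L]\times[0,L]$ under the lattice generated by $(2L,0)$ and $(L,L)$. The *cells* of this brick wall are its faces $f$, edges $e$ of length $L$, and vertices $v$. Each face has six neighbours, and three faces meet at each vertex.

Colour the faces $1,2,3$ so that neighbours differ. At the origin, let the lower, upper left and upper right faces have colours $1,2,3$ respectively.

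A *labeling* $g$ assigns $g_f\in G$ to each face. Write $g_c$ for the labels of the one, two or three faces containing the cell $c$, ordered by colour.

For a function on $G^n$, let $\Delta_i$ take the difference between two values of the $i$-th variable. Call a Borel function $\theta:G^n\to\mathbb T$ *closed* if $\Delta_1\cdots\Delta_n\theta$ is invariant. A function is of *lower order* if it is a finite sum of Borel functions that each omit a variable.

**Lemma 4.1.** *A closed $\theta$ has a class $[\theta]\in H^n(G,\mathbb T)$, additive in $\theta$, with these properties.*

*(a) If $\nu$ is an $n$-cocycle, then $\nu(1,\cdot)$ is closed and has class $[\nu]$.*

*(b) $[\theta]=0$ if and only if $\theta$ is an invariant function plus one of lower order.*

*(c) For $n=2$, exchanging the variables reverses the sign of the class.*

*Proof.* Extend functions linearly to integer combinations of tuples. Write $\otimes$ for concatenation and $\partial$ for the alternating boundary. With the formal differences $y_i=g_i-g_{i-1}$, put
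$$T(g_0,\dots,g_k)=g_0\otimes y_1\otimes\dots\otimes y_k .$$
Both $\partial T$ and $T\partial$ send this tuple to $y_1\otimes\dots\otimes y_k$, the latter by telescoping.

Define $J=0$ in degree zero, and recursively $J\mathbf g=g_0\otimes(T\mathbf g-\mathbf g-J\partial\mathbf g)$. Induction gives $T-1=\partial J+J\partial$. Both $T$ and $J$ are universal finite formulas, so they preserve measurability and invariance. Hence $\nu\circ T$ is cohomologous to $\nu$ for every cocycle $\nu$.

For closed $\theta$, the function $\nu_\theta=\theta\circ\partial T$ is an invariant cocycle. Define $[\theta]=[\nu_\theta]$.

(a) If $\theta=\nu(1,\cdot)$, the cocycle identity shows that $h\theta-\theta$ is of lower order and that $\theta\circ\partial=\nu$. So $\theta$ is closed and $\nu_\theta=\nu\circ T$.

(b) Lower-order functions give $\nu_\theta=0$, and an invariant $\theta$ gives the coboundary $\theta\circ T\circ\partial$. Conversely, the only term of $y_1\otimes\dots\otimes y_n$ containing all of $g_1,\dots,g_n$ is $(g_1,\dots,g_n)$. Thus $\theta=\nu_\theta(1,\cdot)$ up to lower order. If $\nu_\theta=m\circ\partial$ with $m$ invariant, this equals $m$ up to lower order.

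(c) We may take $\theta=\nu(1,\cdot)$. The cocycle identity gives $\nu(1,g,h)+\nu(1,h,g)=\nu(g,h,g)+\nu(1,g,g)$. Apply (b). ∎

A *phase function* is a formal sum $\theta=\sum_c\theta_c(g_c)$ of Borel terms. Its difference $\Delta_f\theta$ in one label is a finite sum. We identify phase functions with the same differences, and call $\theta$ *invariant* if all $\Delta_f\theta$ are invariant.

Every phase function has a unique *normalized* form, in which $\theta_c$ vanishes when one of its arguments is $1$. The normalized term $\theta_c$ is the iterated difference in the faces containing $c$, based at the constant labeling $1$.

**Lemma 4.2.** *Let $\theta$ be an invariant phase function.*

*(a) Each vertex term $\theta_v$ is closed, and $[\theta_v]=-[\theta_{v'}]$ if $v,v'$ are the endpoints of an edge.*

*(b) If these classes vanish, then $\theta=\sum_cm_c(g_c)+\sum_f\chi_f(g_f)$. Here each $m_c$ is invariant and $\chi_f(hg)=\chi_f(h)+s(h)\chi_f(g)$. If only finitely many different functions $\theta_c$ occur, the same can be arranged for $m_c$ and $\chi_f$.*

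*Proof.* (a) The triple difference of $\theta$ in the faces at $v$ equals that of $\theta_v$, so $\theta_v$ is closed.

Let $e$ join $v,v'$ and separate $f,f'$. The third faces at $v$ and $v'$ have the same colour. Give both the label $a$, and let $\eta(g_f,g_{f'},a)=\theta_e+\theta_v+\theta_{v'}$. Then $\Delta_f\Delta_{f'}\eta$ is invariant. Hence so is
$$\eta(g_f,g_{f'},a)-\eta(a,g_{f'},a)-\eta(g_f,a,a)+\eta(a,a,a).$$
This equals $\theta_v+\theta_{v'}$ up to lower order. Apply Lemma 4.1(b).

(b) By Lemma 4.1(b), after subtracting invariant terms we may assume there are no vertex terms. Then each $\theta_e$ is closed. For an oriented edge, let $\mu(e)\in H^2(G,\mathbb T)$ be its class, with the left face as first variable. Reversing $e$ reverses the sign, by Lemma 4.1(c).

Give all six neighbours of a face $f$ the same label $a$, and let $\eta(g_f,a)$ be the sum of the terms involving $f$. Then $\eta(g_f,a)-\eta(a,a)$ is invariant, so $\mu$ sums to zero around $f$. Since the plane is simply connected,
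$$\mu(e)=[\lambda_{\mathrm{head}(e)}]-[\lambda_{\mathrm{tail}(e)}]$$
for some 2-cocycles $\lambda_v$.

List the labels around $v$ counterclockwise. The invariant function
$$\lambda_v(g_1,g_2,g_3)=\lambda_v(1,g_1,g_2)+\lambda_v(1,g_2,g_3)-\lambda_v(1,g_1,g_3)$$
is a sum of edge terms. Subtracting these functions for all $v$ makes $\mu=0$. Subtracting further invariant terms leaves only face terms. Invariance of their differences says that $\chi_f=\theta_f-\theta_f(1)$ obeys the stated identity.

For the last assertion, choose the $\lambda_v$ from fixed representatives of the finite group $H^2(G,\mathbb T)$. All other choices are local. ∎

Define $\kappa(\theta)$ to be the class $[\theta_v]$ at the origin. By (a) it can be read off at any vertex, with a sign depending only on that vertex.

## 5. Framings

We attach regions $M_c\subset N_c$ to each cell.

- For a face, $N_f=f$, and $M_f$ consists of its sites farther than $\ell$ from $\partial f$.
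- For an edge, in coordinates where $e=[0,L]\times\{0\}$, put $N_e=[2\ell,L-2\ell]\times[-\ell,\ell]$ and $M_e=[3\ell,L-3\ell]\times[-\ell,\ell]$.
- For a vertex, $N_v=M_v=v+[-3\ell,3\ell]^2$.

The $M_c$ cover all sites. The $N_c$ of cells of the same dimension are disjoint.

Write $V\cdot\varphi=\varphi(V^*\,\cdot\,V)$, and write $\varphi_X$ for the restriction to $X$. Call $\varphi$ *$\delta$-empty* on $X$ if $\varphi(1-P_X)\le\delta^2$.

**Definition.** A *$\delta$-framing* of an SPT state $\psi$, at scale $\ell$ and with bound $b$, consists of an invariant product state $\omega$ and unitaries $V_c(g_c)\in\mathcal A_{N_c}$. The unitaries are strongly Borel in the labels and satisfy $V_c(hg_c)=\beta_h(V_c(g_c))$. For all labels we require:

- **(F)** $V_f(1)$ is within $\delta$ of a unitary implementing $\alpha_f^{-1}$, for some evolution $\alpha$ with bound $b$ and $\psi=\omega\circ\alpha$. This $\alpha$ may depend on $f$. The state $V_f\cdot\psi$ is $\delta$-empty on $M_f$.
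- **(E)** Conjugation by $V_e$ enlarges supports by at most $4\ell$. If $e$ separates $f,f'$, then $V_eV_fV_{f'}\cdot\psi$ is $\delta$-empty on $M_e$.
- **(V)** Applying to $\psi$ the three face gates at $v$, then the three edge gates, then $V_v$, gives a state that is $\delta$-empty on $M_v$.

By (LR1), exact truncations satisfy (F) with $\delta\to0$ as $\ell\to\infty$.

### 5.1 Existence

**Proposition 5.1.** *Assume all sites are infinite-dimensional. Suppose all face gates and some edge and vertex gates are given, satisfying the definition with error $\delta$. A vertex gate is given only together with its three edge gates. Then these gates extend to a $\delta'$-framing, where $\delta'\to0$ as $\delta\to0$ and $\ell\to\infty$ at fixed $b$.*

*Proof.* Write $\simeq$ for equality of states up to $o(1)$ in norm, in this limit. We use two elementary facts.

(i) If $\varphi$ is $o(1)$-empty on $X$, then $\varphi\simeq\varphi_{X^c}\otimes\omega_X$. For infinite $X$ it suffices that $\sum_{x\in X}\varphi(n_x)=o(1)$.

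(ii) If $\varphi$ is pure, $X$ is finite and $\varphi\simeq\varphi_X\otimes\varphi_{X^c}$, then some unitary on $X$ makes $\varphi$ $o(1)$-empty on $X$.

For (ii), let $\lambda_i$ be the eigenvalues of $\varphi_X$. The projection onto the GNS vector of $\varphi$ has expectation $\sum\lambda_i^3$ in $\varphi_X\otimes\varphi_{X^c}$. So the largest eigenvalue is $1-o(1)$.

Conditions (E) and (V) involve at most three face gates, so we may take the face gates to be exact truncations. We first work at fixed labels.

*Step 1: an infinite domain wall.* Let $e=[0,L]\times\{0\}$, with $f$ above and $f'$ below. The two face gates implement $\alpha_f^{-1}$ and $(\alpha'_{f'})^{-1}$, where $\psi=\omega\circ\alpha=\omega\circ\alpha'$. Here the labels have been absorbed into $\alpha$ and $\alpha'$. Truncate to half-planes instead, and put
$$\zeta=\psi\circ(\alpha_{\rm upper}\otimes\alpha'_{\rm lower})^{-1}.$$
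This is a pure state obtained from $\omega$ by an evolution with bound $b'$. By (LR1),
$$\zeta(n_x)\le b'(|x_2|),\qquad\zeta_{N_e}\simeq(V_fV_{f'}\cdot\psi)_{N_e}.\tag{3}$$

*Step 2: one cut.* For an integer $j$, let $Q_j=(j,0)+[-\ell,\ell]^2$. We claim that a unitary on $Q_j$ brings $\zeta$ within $o(1)$ of a state that factorizes across the line $x_1=j$. Take $j=0$ and $Q=Q_0$.

By (3), the sum of $\zeta(n_x)$ over the sites outside $Q$ with $|x_2|>|x_1|$ is $o(1)$. On the remaining sites outside $Q$, apply (LR1), deleting the terms that cross the line $x_1=0$. The error is $O(\sum_{r\ge\ell}rb'(r))=o(1)$. With (i), this gives
$$\zeta_{Q^c}\simeq\zeta_{Y_-}\otimes\zeta_{Y_+},\tag{4}$$
where $Y_\pm$ are the right and left halves of $Q^c$.

The GNS space of $\zeta$ is $\mathcal H_Q\otimes\mathcal K$. The von Neumann algebras $\mathcal M_\pm$ of $Y_\pm$ commute and generate $B(\mathcal K)$, so they are factors. The two sides of (4) are thus factor states on $\mathcal A_{Y_-}\otimes_{\min}\mathcal A_{Y_+}$ at distance less than $2$, and hence are quasi-equivalent. Therefore $\mathcal M_-\bar\otimes\mathcal M_+\cong B(\mathcal K)$. Both factors are then of type I, and $\mathcal K=\mathcal K_-\otimes\mathcal K_+$.

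By Kaplansky's theorem, (4) is now a trace-norm estimate for density matrices on $\mathcal K$. Purify $\zeta_{Y_-}$ in the left half of $Q$ and $\zeta_{Y_+}$ in the right half. There is room because the sites are infinite-dimensional. By Uhlmann's theorem, a unitary on $Q$ maps the GNS vector to within $o(1)$ of the product of these purifications. This proves the claim.

*Step 3: edge gates.* Make these cuts at $j=3\ell,5\ell,\dots,97\ell$. The squares $Q_j$ tile $N_e$, and none crosses another's cutting line. So the resulting state nearly factorizes across all these lines.

The slab between consecutive lines is $o(1)$-empty outside $Q_{j+\ell}$, by (3). By (i) and (ii), a unitary on $Q_{j+\ell}$ makes the state $o(1)$-empty on that square. These squares tile $M_e$. Let $V_e$ be the product of the two layers. Then (E) follows from (3).

*Step 4: vertex gates.* After the three face gates at $v$, the state is obtained from $\omega$ by an evolution with bound $b'$. By (LR1), it nearly factorizes between the square of radius $7\ell$ about $v$ and the exterior of the square of radius $9\ell$.

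After the three edge gates, it therefore nearly factorizes between $N_v$ and the exterior of the square of radius $13\ell$. The annulus between these is $o(1)$-empty, by (F) and (E). Facts (i) and (ii) give $V_v$.

*Step 5: dependence on the labels.* For each cell, fix its first label to be $1$. The density matrix on which $V_c$ acts is a Borel function of the other labels, with values in the separable space of trace-class operators. Partition the labels into countably many Borel sets on which it varies by at most $1/\ell$, and use one gate on each set. Extend by equivariance. This preserves (E) and (V), because $\psi$ and $\omega$ are invariant. ∎

A *framing sequence* consists of $\delta_\ell$-framings for all large $\ell$, with fixed $\omega$ and $b$, such that $\delta_\ell\to0$. We also call a framing of $\psi\otimes\pi$, for an invariant product state $\pi$, a framing of $\psi$.

To apply Proposition 5.1 to any SPT state, add *blank* ancillas $\ell^2(\mathbb N)$ in a basis state, with $G$ acting trivially or by conjugation. Thus every SPT state has a framing sequence.

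**Lemma 5.2.** *An SPT state on a spin system, stacked with blanks, has a framing sequence in which, at each scale, only finitely many maps $V_c$ occur up to translation.*

*Proof.* Use an evolution that acts on the spins only. At fixed $\ell$, choose the gates $V_f(1)$ from finite $1/\ell$-nets in the finite-dimensional unitary groups.

Condition (E) depends only on the site types, the two face gates, and the density matrix of the spins on $f\cup f'$. By compactness, the edges fall into finitely many classes in which the first two data agree and the third varies by at most $1/\ell$. Use one edge gate for each class. Then do the same for the vertices. ∎

### 5.2 The index of a framing

Let $C(g)$ be the circuit that applies all face gates, then all edge gates, then all vertex gates. By (F), (E) and (V), the state $C(g)\cdot\psi$ is $O(\delta)$-empty on every face. From now on, constants in $O(\delta)$ are absolute.

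If $g,g'$ differ on finitely many faces, then $D(g',g)=C(g')C(g)^{-1}$ is a local unitary, because the distant gates cancel. If they differ only at $f$, it involves only the gates of $f$ and of its edges and vertices. It then depends only on the labels of $f$ and its neighbours. Put
$$z(g',g)=\arg\omega(D(g',g)).$$

Suppose the labelings considered differ on at most seven faces. The unitary $D(g',g)$ maps $C(g)\cdot\psi$ to $C(g')\cdot\psi$, and both states are $O(\delta)$-empty on its support. Hence
$$D(g',g)\Omega=e^{iz(g',g)}\Omega+O(\delta).\tag{5}$$
This and equivariance give
$$z(g'',g)=z(g'',g')+z(g',g)+O(\delta),\qquad z(hg',hg)=s(h)z(g',g).\tag{6}$$

**Lemma 5.3.** *For $\delta$ below an absolute constant, a $\delta$-framing determines an invariant phase function $\theta$ with $\Delta_f\theta=z+O(\delta)$. Each $\theta_c$ depends only on $\omega$ and the gates within distance $10L$ of $c$. The construction is additive under tensor products of framings.*

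*Proof.* Put $\Theta(g)=z(g,1)$. For a set $S$ of at most seven faces, let $\Theta_S$ be the iterated difference of $\Theta$ in these faces, based at $1$. If $S$ contains two non-neighbouring faces, then $\Theta_S=O(\delta)$, by (6) and the locality of $z$. Every other nonempty $S$ is the set of faces containing some cell $c$, and we put $\theta_c^0=\Theta_S$. Möbius inversion on $f$ and its six neighbours gives $\Delta_f\theta^0=z+O(\delta)$.

By (6), the normalized terms of $h\theta^0-\theta^0$ are uniformly $O(\delta)$. Lift them to small real numbers, obtaining a real-valued phase function $r(h)$. The identity
$$r(hk)=r(h)+h\,r(k)$$
holds modulo $2\pi$. All its terms are small, so it holds exactly.

Put $\bar r=\int r(k)\,dk$, so that $\bar r=r(h)+h\bar r$. Then $\theta=\theta^0+\bar r$ is invariant. Each step is local and additive. ∎

The *index of the framing* is $\kappa(\theta)$.

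## 6. Invariance and model states

**Proposition 6.1.** *If $\psi_1\approx\psi_2$, then any framing sequences of $\psi_1$ and $\psi_2$ have equal indices for all large $\ell$.*

*Proof.* Ancillas on which the gates act trivially do not change $z$. So we may assume that $\psi_2=\psi_1\circ\sigma$ on one system with infinite-dimensional sites, with $\sigma$ symmetric.

Let $\sigma_+$ be its truncation to the right half-plane, and put $\psi=\psi_1\circ\sigma_+$. This state is invariant and equals $\psi_1$ on the left half-plane. By (LR1), it is $o(1)$-close to $\psi_2$ on sets of diameter $O(L)$ in $\{x_1\ge L\}$.

Let $\omega_1,\omega_2$ be the reference states of the two sequences. Let $\omega$ equal $\omega_1$ on the left and $\omega_2$ on the right. Then $\omega_i=\omega\circ\rho_i$ for on-site evolutions $\rho_1$ on the right and $\rho_2$ on the left. Whenever $\psi_i=\omega_i\circ\alpha_i$,
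$$\psi=\omega\circ(\rho_1\alpha_1\sigma_+)=\omega\circ(\rho_2\alpha_2\sigma^{-1}\sigma_+).$$
On faces in the left half-plane, the first evolution has the same truncation as $\alpha_1$. On faces in the right half-plane, the second has the same truncation as $\alpha_2$.

So for $\psi$ we may use the gates of the first framing in $\{x_1\le-10L\}$ and those of the second in $\{x_1\ge10L\}$. Choose the remaining face gates by truncation, and complete the framing by Proposition 5.1.

By Lemmas 4.2(a) and 5.3, its index can be computed at the vertex $(-100L,0)$, giving the first index. It can also be computed at $(100L,0)$, giving the second. ∎

We next compute the index of the model states of [2]. Put $L^2(G)$ at each site, with $G$ acting by left translation, composed with complex conjugation when $s=-1$. Let $\Omega_x$ be the constant function, and denote the site variables by $a_x$.

With unit vectors $\mathbf e_1,\mathbf e_2$, triangulate the lattice by the ordered triangles $t=(x,x+\mathbf e_2,x+\mathbf e_1+\mathbf e_2)$ of sign $\epsilon_t=1$ and $t=(x,x+\mathbf e_1,x+\mathbf e_1+\mathbf e_2)$ of sign $\epsilon_t=-1$.

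Let $\nu$ be a normalized 3-cocycle, meaning that it vanishes when two consecutive arguments agree. Every class has such a representative. Define
$$\Psi_\nu=\prod_t\exp\big(i\epsilon_t\nu(1,a_t)\big)\cdot\omega .$$
The gates commute and give an evolution $\alpha$ of range one, with a bound independent of $\nu$. By the cocycle identity, $\sum_t\epsilon_t(\nu(h,a_t)-\nu(1,a_t))$ telescopes. Hence $\alpha^h=\alpha$ as automorphisms, and $\Psi_\nu$ is an SPT state.

**Lemma 6.2.** *At every scale, $\Psi_\nu$ has a $0$-framing of index $[\nu]$.*

*Proof.* Let $a_t=(a_0,a_1,a_2)$ be the variables of a triangle, and let $g_t=(g_0,g_1,g_2)$ be the labels of the faces containing its three sites. Put
$$R_t=\nu(g_0,a_0,a_1,a_2)-\nu(g_0,g_1,a_1,a_2)+\nu(g_0,g_1,g_2,a_2).$$
This is $\nu$ evaluated on the standard triangulated prism. Since $\nu=\nu(1,\cdot)\circ\partial$, it equals $\nu(1,a_t)-\nu(1,g_t)$ plus terms on the sides of the prism. The side terms cancel between adjacent triangles. Thus, as formal sums,
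$$\sum_t\epsilon_tR_t=\sum_t\epsilon_t\nu(1,a_t)-\sum_t\epsilon_t\nu(1,g_t).\tag{7}$$

The gates $\exp(-i\epsilon_tR_t)$ commute and are equivariant. Assign to $V_f$ those whose triangles are kept in $\alpha_f$. For these, $R_t=\nu(g_f,a_t)$, as (F) requires. Assign each remaining gate to $V_e$ if its triangle lies in $N_e$, and otherwise to the vertex $v$ with $t\subset N_v$.

By (7), $C(g)\cdot\Psi_\nu=\omega$, and we obtain a $0$-framing. Also by (7), $D(g',g)$ is a scalar and $\theta=\sum_t\epsilon_t\nu(1,g_t)$. Exactly one triangle meets all three faces at the origin. It has sign $+1$ and meets them in colour order. Lemma 4.1(a) gives the index. ∎

## 7. Index zero implies triviality

**Proposition 7.1.** *For every $b$ there is $\delta_1>0$ such that the following holds. Suppose $\psi$ has, at some scale, a $\delta$-framing with bound $b$, error $\delta\le\delta_1$ and index zero. Then $\psi\approx\mathbf 1$. If $\psi$ lives on a spin system and the framing is as in Lemma 5.2, then $\psi\sim\mathbf 1$.*

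*Proof.* *Step 1: quantum labels.* At each site add a spare qubit and a copy of $L^2(G)$ in the constant state. Use one copy in each face $f$ to hold the label $g_f$. By equivariance, the controlled gates
$$\widehat V_c=\int^\oplus V_c(g_c)\,dg_c$$
are invariant.

By Lemma 4.2(b), write $\theta=\sum m_c+\sum\chi_f$. Let $\mathcal S$ apply the controlled face, edge and vertex gates, followed by the multiplication operators $e^{-im_c}$. This is a circuit of invariant gates, of bounded depth and range $O(L)$. Let $\varphi$ be the state it produces from $\psi$ and the ancillas.

Let $\omega'$ be the product state that equals $\omega$ on the original system and $e^{i\chi_f}$ on the label of $f$, and leaves the unused ancillas unchanged. It is invariant, by the identity for $\chi_f$.

*Step 2: $\varphi$ is locally close to $\omega'$.* On the original system, $\varphi$ is the Haar average of the states $C(g)\cdot\psi$. So it is $O(\delta)$-empty on each face.

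The projection of the label of $f$ onto $e^{i\chi_f}$ has expectation
$$\iint e^{i\Delta_f\theta(g',g)}\,\big(C(g)\cdot\psi\big)\big(D(g',g)^*\big)\,dg'_f\,dg,$$
where $g'$ differs from $g$ only at $f$. The integrand depends on finitely many labels. By (5) and Lemma 5.3, it equals $1+O(\delta)$.

*Step 3: removing the error.* Group the sites into $L\times L$ blocks, two in each face. Let $n'_B$ be the projection complementary to $\omega'$ on a block $B$. Step 2 gives $\varphi(n'_B)=O(\delta)$.

The state $\varphi$ is obtained from $\omega'$ by on-site rotations, an evolution with bound $b$, and $\mathcal S$. By Section 2, in block units this has a spread depending only on $b$, and not on $L$. For small $\delta$, Corollary 3.4 gives a symmetric evolution of the blocked lattice taking $\varphi$ to $\omega'$. It is also a symmetric evolution of the original lattice. Thus $\psi\approx\mathbf 1$.

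*Step 4: finite-dimensional ancillas.* For a framing as in Lemma 5.2, only finitely many different gates and functions $\chi_f$ occur, by Lemmas 5.3 and 4.2(b).

By Peter–Weyl, there are finite-rank invariant projections $\Pi$ on the one-site ancilla space, including the blank, that increase to $1$. Choose their ranges to contain the finitely many initial and final ancilla vectors. Write $\Pi_X$ for their product over $X$.

Write each gate of $\mathcal S$ as $e^Y$ with $Y$ invariant and skew-adjoint. If its support is $X$, replace it by $\exp(\Pi_XY\Pi_X)$. The new gates are invariant and commute with every $\Pi_{\{x\}}$. They converge strongly to the old ones as $\Pi\to1$.

Each expectation $\varphi(n'_B)$ involves boundedly many gates, of finitely many types. These act on an initial density matrix supported in one of finitely many finite-dimensional subspaces. So the expectations converge uniformly in $B$.

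Fix $\Pi$ so large that the hypothesis of Corollary 3.4 still holds. Step 3 now takes place entirely in a spin system, and gives $\psi\sim\mathbf 1$. ∎

## 8. Finite-dimensional representatives

**Proposition 8.1.** *For every $\nu$ there is an SPT state $\psi_\nu\approx\Psi_\nu$ on a spin system. It is a gapped ground state of a translation-invariant, finite-range, invariant interaction.*

*Proof.* The parent interaction $p_x=\alpha^{-1}(n_x)$ of $\Psi_\nu$ is invariant and supported in $B_1(x)$. Let $\Pi$ be a finite-rank invariant projection on $L^2(G)$ whose range contains the constants. We define two more interactions.

First, put
$$h_x=\Pi_{B_1(x)}\,p_x\,\Pi_{B_1(x)}+1-\Pi_{B_1(x)} .$$
It is invariant, and $p_x\le2h_x$ by Cauchy–Schwarz. Also $\Psi_\nu(h_x)\to0$ as $\Pi\to1$.

Second, arrange the gates of $\alpha$ periodically in finitely many layers, and compress their generators by $\Pi$ as in Section 7. This gives a circuit $\alpha'$ with parent interaction $p'$. As $\Pi\to1$, the operators $p'_x$ converge strongly to $p_x$, within a fixed support. By periodicity, $\Psi_\nu(p'_x)\to0$ uniformly in $x$.

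For large $\Pi$, all of $p,h,p'$ are therefore adapted to $\Psi_\nu$, the last by Lemma 3.3. Apply Proposition 3.2 to the path $p\to h\to p'$.

The first segment gives a symmetric evolution from $\Psi_\nu$ to a gapped ground state $\widetilde\psi$ of $h$. The second gives an evolution $\sigma'$ with $\widetilde\psi\circ\sigma'=\omega\circ\alpha'$, by the uniqueness in Lemma 3.3.

The terms of $h$ and $p'$ commute with every $\Pi_{\{y\}}$. By (2), so do the generators of $\sigma'$, and those of $\alpha'$ do by construction. Hence $\widetilde\psi=\omega\circ\alpha'\circ\sigma'^{-1}$ is supported on the spin system with sites $\mathcal K=\operatorname{ran}\Pi$, and is an evolved product state of that system. Call it $\psi_\nu$ there. It is a gapped ground state of the compression of $h$.

Finally, $\psi_\nu\approx\widetilde\psi$. Indeed, on each site $\mathcal K\otimes L^2(G)$, use the invariant gate that swaps the factors of $\mathcal K\otimes\mathcal K$ and fixes the orthogonal complement. ∎

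## 9. Proofs of the main results

**Proof of Theorem 1.** Take a framing sequence of $\psi$, with indices $\kappa_\ell$. Fix a large scale $\ell_0$ and choose $\nu$ with $[\nu]=-\kappa_{\ell_0}$. By Lemma 6.2, the tensor product framing of $\psi\otimes\Psi_\nu$ at this scale has index zero. Its bound does not depend on $\nu$, so Proposition 7.1 applies if $\ell_0$ was large enough. Thus $\psi\otimes\Psi_\nu\approx\mathbf 1$.

An invariant product state has a framing in which all gates are $1$. Proposition 6.1 therefore gives $\kappa_\ell+[\nu]=0$ for all large $\ell$. Define $\kappa(\psi)$ to be this eventual value of $\kappa_\ell$.

By Proposition 6.1, $\kappa(\psi)$ is independent of the sequence and invariant under $\approx$. By Lemma 5.3 it is additive. This proves (a) and the "only if" in (b). Lemma 6.2 and Proposition 8.1 prove (c).

Now suppose $\kappa(\psi)=\kappa(\psi')$. By (c), choose an SPT state $\varphi$ on a spin system with the opposite index. Lemma 5.2 and Proposition 7.1 give $\psi\otimes\varphi\sim\mathbf 1$ and $\varphi\otimes\psi'\sim\mathbf 1$. Hence
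$$\psi\sim\psi\otimes\varphi\otimes\psi'\sim\psi'.\qquad∎$$

**Proof of Theorem 2.** The index $\kappa$ is still an additive invariant, since invariant gates give symmetric evolutions. For finite $G$, the $\Psi_\nu$ are circuit states on spin systems. By the stacking argument above, it remains to disentangle a circuit state of index zero.

For circuits, (LR1) holds with $b'$ of bounded support. So for large $\ell$ all the approximations in Steps 1–4 of Proposition 5.1 are equalities. There are finitely many labels, so Step 5 needs no approximation.

If $d$ bounds the dimensions of the original spins, the density matrix in (4) has rank at most $d^{4\ell^2}$, and so do its two factors. Blanks of this finite dimension therefore suffice for exact cuts.

We obtain a $0$-framing on a spin system, and its index is zero for large $\ell$. The circuit $\mathcal S$ of Section 7 then produces $\omega'$ exactly. ∎

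The conventions of [12] require product states with neutral vectors. This is also achieved. On the vertical edges of each row of bricks, choose functions $\eta_e$ obeying the same identity as $\chi_f$, with $\chi_f=\eta_{\mathrm{right}(f)}-\eta_{\mathrm{left}(f)}$. Then $\sum\chi_f$ is a sum of invariant terms $\eta_e(g_f)-\eta_e(g_{f'})$, which can be absorbed into the $m_e$.

**Proof of Corollary 3.**

1. Add ancillas with the interaction $\sum n_x$, so that the ground states satisfy $\psi_1=\psi_0\circ\sigma_1$ for a symmetric path $\sigma_t$. Then $\psi_0\circ\sigma_t$ is a gapped ground state of $\sigma_t^{-1}(H_0)$. Follow this by the segment from $\sigma_1^{-1}(H_0)$ to $H_1$. Inequality (1) for $\psi_1$ holds at both ends, and hence along the segment.

2. Sopenko's index is constant on phases and attains every class on the cocycle models [8]. By Theorem 1, it is a surjection between finite sets of equal size.

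3. Write $\psi^\circ$ for a copy of $\psi$ with trivial $G$-action. Consider the homomorphism $([\varphi],[\nu])\mapsto[\varphi^\circ\otimes\psi_\nu]$. If $\psi'$ is an inverse of $\psi$, then $\psi\sim(\psi\otimes\psi'^\circ)\otimes\psi^\circ$, and the first factor is an SPT state. So the map is onto. Forgetting the symmetry recovers $[\varphi]$, and stacking with the inverse of $\varphi^\circ$ then recovers $[\nu]$. So it is injective. ∎
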